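\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{facts}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\newtheorem{que}[thm]{Question}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\CPb{\overline{\mathbb CP^2}}
\title{Infinitely many exotic disks in the 4-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K45, 57R55, 57R65}
\keywords{exotic disks, Whitehead double, knot-surgery, vanishing cycles}

\begin{document}
\begin{abstract}
We study how many smooth disks in $B^4$ can lie in one topological isotopy class.
We prove that the untwisted Whitehead double of $4_1\#4_1$ bounds infinitely many ribbon disks with group $\Z$, any two of which are isotopic rel boundary topologically but not smoothly.
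It follows that the group of any smooth disk in $B^4$ is the group of an infinite exotic family.
We also find a knot bounding infinitely many topologically isotopic disks with group $\Z$ whose exteriors are pairwise non-diffeomorphic.
The disks are distinguished by embedding their exteriors in blown-up knot-surgeries of $E(2)$, with the help of three parallel vanishing cycles.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Slice disks of a fixed knot}
By a \emph{disk} in $B^4$ we mean a smooth, properly embedded one.
Its \emph{group} is the fundamental group of its exterior.
Two disks with the same boundary are \emph{equivalent rel boundary} if a diffeomorphism of $B^4$ fixing $S^3$ pointwise carries one to the other.
Disks that are smoothly isotopic rel boundary are equivalent in this sense.
We call two disks \emph{exotic} if they are topologically isotopic rel boundary but not equivalent rel boundary.

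Conway and Powell \cite{CP1,CP2} proved that any two disks with group $\Z$ and the same boundary are topologically isotopic rel boundary.
The smooth statement is false, and it is natural to ask how badly it fails.

\begin{prob}\label{mainprob}
\leavevmode
\begin{itemize}
\item Can a knot bound infinitely many pairwise exotic disks? Can these disks have group $\Z$?
\item Can their exteriors be pairwise non-diffeomorphic?
\end{itemize}
\end{prob}

\subsection{Exotic surfaces in $B^4$}
For surfaces of positive genus, infinite exotic families were constructed by Juh\'asz, Miller and Zemke \cite{JMZ}.
They use rim surgery along an essential curve in the surface, and a disk has no such curve.

Exotic pairs of disks go back to Akbulut \cite{Ak}, and were constructed systematically by Hayden \cite{H}.
Hayden and Sundberg \cite{HS} detected such pairs with Khovanov homology.
Dai, Mallick and Stoffregen \cite{DMS} obtained arbitrarily large finite families.
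Guth, Hayden, Kang and Park \cite{GHKP} showed that disks distinguished by knot Floer homology have exotic Whitehead doubles.
Their invariant takes values in a finite group determined by the knot, so it separates only finitely many disks.

In another direction, Gompf \cite{G1,G2} constructed infinite order corks from the exterior of the standard ribbon disk for $4_1\#4_1$, and from related disks.
The powers of his cork twist produce infinitely many roll-spun disks, which were also studied by Juh\'asz and Zemke \cite{JZ}.
These disks have non-abelian group, and the twist changes the kernel of the map from the knot group to the disk group.
So they are not exotic.
Corks for rim-surgered closed surfaces are studied by Zhang \cite{Z}.
As far as we know, Problem~\ref{mainprob} has remained open.

\subsection{Main results}
We answer all parts of Problem~\ref{mainprob} affirmatively.
Let $J$ be an untwisted Whitehead double of $4_1\#4_1$, where $4_1$ is the figure-eight knot.
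The two choices of clasp give mirror images, so the choice does not matter.
We write $\natural$ for the boundary sum of disks.

\begin{thm}\label{main}
The knot $J$ bounds ribbon disks $D_k$, $k\in\Z$, with group $\Z$, which are pairwise exotic.
More generally, for every disk $D'$ in $B^4$, the disks $D_k\natural D'$ are pairwise exotic.
\end{thm}

\begin{cor}\label{cor}
If $\pi$ is the group of a disk in $B^4$, then some knot bounds infinitely many pairwise exotic disks with group $\pi$.
\end{cor}
\begin{proof}
Let $D'$ have group $\pi$.
The group of $D_k\natural D'$ is the amalgam of $\Z$ and $\pi$ along a meridian, which is $\pi$.
Now apply Theorem~\ref{main}.
\end{proof}

The disks $D_k$ are carried to one another by diffeomorphisms of $B^4$ that move the boundary.
This can be avoided by changing the knot.

\begin{thm}\label{main2}
There is a knot in $S^3$ bounding infinitely many disks with group $\Z$ which are topologically isotopic rel boundary and have pairwise non-diffeomorphic exteriors.
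\end{thm}

Our monodromy factorization comes from Tange \cite{T}.
He writes the monodromy of $E(n)$ so that many vanishing cycles are parallel.
In a knot-surgery he sends them to different meridians of the knot, where each one cancels a 1-handle.
We use one block of his factorization, which has three parallel cycles and one transverse cycle.
Two of the parallel cycles go to two meridians of a twist knot, and produce a copy of the exterior of Gompf's disk.
The transverse cycle and a rim torus produce a punctured torus attached to this copy.
The third parallel cycle cancels one of the two 1-handles of the punctured torus.
What remains is the exterior of a disk with group $\Z$.

The union of $D_0$ and $D_k$ is a 2-knot with group $\Z$, about which our argument says nothing.

\begin{que}
Are the spheres $D_0\cup\overline{D_k}\subset S^4$ smoothly unknotted?
\end{que}

\section*{Acknowledgements}
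Besides the factorization in \cite{T}, this article rests on three earlier ideas.
The relation between a torus twist on the boundary of $(S^3-\nu(4_1))\times I$ and knot-surgery by twist knots is due to Gompf \cite{G1}; Steps 1 and 3 of Section~\ref{proofmain} are a version of his argument.
The use of Whitehead doubling to make disks topologically isotopic is taken from \cite{GHKP}.
The removal of boundary symmetries in Section~\ref{proofmain2} adapts the method of Akbulut and Ruberman \cite{AR}.
The new point is Step 2, which shows that Gompf's twist is still detected by integer Seiberg--Witten invariants after doubling.

\section{Preliminaries}
Throughout, $I=[0,1]$, circles are copies of $\R/\Z$, and $\nu(A)$ is a tubular neighborhood of $A$.
Corners are smoothed without comment.

\subsection{Knot-surgery}\label{knotsurgery}
Let $E^\circ$ be the exterior of a regular fiber in $E(2)$.
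Write
$$\partial E^\circ=S^1_s\times S^1_m\times S^1_\theta ,$$
where $S^1_s\times S^1_m$ is the fiber.
For a knot $K\subset S^3$ put
$$E(2)_K=E^\circ\cup\bigl(S^1_s\times(S^3-\nu(K))\bigr),$$
where the meridian of $K$ is glued to $S^1_m$ and the longitude to $S^1_\theta$.
This manifold is simply connected.

For a closed 4-manifold $X$ with $b^+>1$, let $\|X\|$ be the largest absolute value of its Seiberg--Witten invariants.

\begin{facts}\label{SW}
For every homotopy 4-sphere $\Sigma^4$, the number $\|E(2)_K\#\CPb\#\Sigma^4\|$ is the largest absolute value of a coefficient of the Alexander polynomial $\Delta_K$.
\end{facts}

This follows from the formula $SW_{E(2)_K}=\Delta_K(t^2)$ of Fintushel and Stern \cite{FS}, and from the blow-up formula for a negative definite summand with $b_1=0$ \cite{KMT}.

\subsection{Twist knots}\label{twistknots}
Let $S^3=V_1\cup V_2$ be the genus one Heegaard splitting.
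Choose meridian disks $d_i\subset V_i$ whose boundaries $a_1$ and $a_2$ meet once.
Let $\delta$ be a small disk in the Heegaard torus disjoint from $a_1\cup a_2$, and let $\Sigma$ be the closure of its complement.
So $\Sigma$ is a punctured torus, and $\gamma=\partial\Sigma$ is an unknot.

The cores of $V_1$ and $V_2$ form a Hopf link.
Join them by a straight band which crosses $\delta$ once and misses $\Sigma\cup d_1\cup d_2$, and call the resulting knot $K_0$.
It is disjoint from $\Sigma$, and it meets each $d_i$ in one point.
Let $K_k$ be the twist knot obtained by putting $k$ full twists in the band.
Equivalently, $K_k$ is the image of $K_0$ after $-1/k$-surgery on $\gamma$.
Since $\gamma$ has linking number zero with $K_0$, this surgery takes the longitude of $K_0$ to that of $K_k$.

The oriented resolution of a crossing in the band is the Hopf link.
The skein relation therefore gives
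\begin{equation}\label{alex}
\Delta_{K_k}(t)=\Delta_{K_0}(t)+\varepsilon k\,(t-2+t^{-1})
\end{equation}
for a fixed sign $\varepsilon$.

\subsection{Handle decomposition of a Whitehead double}\label{double}
Let $G$ be a punctured torus, with simple closed curves $c,c'$ meeting once.
Choose distinct points $x,x'\in\partial D^2$.
Let $H$ be obtained from $G\times D^2$ by attaching a 2-handle along $c\times\{x\}$, with framing $-1$ relative to $G\times\{x\}$.
The \emph{attaching circle} of $H$ is $\eta=\partial G\times\{0\}$, with the product framing.
Let $h$ be a further 2-handle along $c'\times\{x'\}$, with framing $0$ relative to $G\times\{x'\}$.

\begin{lem}\label{kinky}
\leavevmode
\begin{enumerate}
\item $H\cong S^1\times B^3$, and $\eta$ is null-homotopic in $H$.
\item $H\cup h$ is a standard 2-handle $D^2\times D^2$ with framed attaching circle $\eta$.
The cocore of $h$ is the standard disk bounded by a Whitehead curve in $D^2\times\partial D^2$.
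\end{enumerate}
\end{lem}
\begin{proof}
Use the usual diagram of $T^2\times D^2$ \cite{GS}.
It shows $G\times D^2$ as two dotted circles, which form the Borromean rings together with the 0-framed curve $\eta$.
The curves $c\times\{x\}$ and $c'\times\{x'\}$ are meridians of the two dotted circles, and their surface framings are $0$.

The $-1$-framed meridian cancels the first dotted circle.
This turns $\eta$ and the second dotted circle $\eta'$ into a Whitehead link.
The framing of $\eta$ stays $0$, because all linking numbers vanish.
This proves (1), and shows that $H$ is the exterior in $B^4$ of the standard disk bounded by $\eta'$.
The handle $h$ fills this disk in again.
It leaves $B^4$ with the 0-framed unknot $\eta$, and $\eta'$ is a Whitehead curve in the complement of $\eta$.
\end{proof}

Let $Y=S^3-\nu(4_1)$, and let $\mu$ be a meridian in the interior of $Y$, with its 0-framing.
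Define
$$W=(Y\times I)\cup H,$$
where the framed circle $\eta$ is glued to $\mu\times\{1\}$.

\begin{prop}\label{exterior}
$W\cup h$ is diffeomorphic to $B^4$.
The cocore $D$ of $h$ is a ribbon disk with exterior $W$, group $\Z$ and boundary $J$.
\end{prop}
\begin{proof}
By Lemma~\ref{kinky}(2), $W\cup h$ is $Y\times I$ with a 0-framed 2-handle attached along a meridian.
This is the product with $I$ of the union of $Y$ and a 3-dimensional 2-handle along a meridian.
Hence it is $B^3\times I$.
The cocore $D_*$ of this 2-handle is the product of a knotted arc with $I$.
It is the standard ribbon disk for $4_1\#\overline{4_1}=4_1\#4_1$.

By the same lemma, $\partial D$ is an untwisted Whitehead double of $\partial D_*$.
The Whitehead curve is a band sum of two parallel cores of $D^2\times\partial D^2$.
Two parallel cocores joined by this band form its standard disk, since a band sum of a two-component unlink that gives the unknot has a trivial band \cite{Sch}.
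So $D$ consists of two parallel copies of $D_*$ and one band, and it is ribbon.

Finally, $\pi_1(Y)$ is normally generated by $\mu$, and $\mu=\eta$ is trivial in $\pi_1(H)$.
By van Kampen's theorem, $\pi_1(W)=\pi_1(H)=\Z$.
\end{proof}

\subsection{The torus twist}\label{torustwist}
The boundary $M=\partial W$ is the 0-surgery on $J$, and it contains $\partial Y\times I$.
Give $\partial Y$ meridional and longitudinal coordinates $(u,v)$.
Define a diffeomorphism $f$ of $M$ by
$$f(u,v,t)=(u,v+t,t)\quad\text{on }\partial Y\times I,$$
and by the identity elsewhere.

The support of $f$ misses the attaching region of $h$.
So $f$ is also a diffeomorphism of $S^3=\partial(W\cup h)$ which is the identity near $J$.
By Cerf's theorem, $f$ is isotopic to the identity of $S^3$.
Hence it extends to a diffeomorphism $F$ of $B^4$ that preserves the radial function.
Put
$$D_k=F^k(D).$$
Each $D_k$ is a ribbon disk with group $\Z$ and boundary $J$.
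Let $W_k$ be its exterior.
We identify $\partial W_k$ with $M$, so that $F^k$ gives a diffeomorphism $W\to W_k$ equal to $f^k$ on the boundary.

\begin{lem}\label{extend}
If $D_j$ and $D_k$ are equivalent rel boundary, then there is a diffeomorphism $W_j\to W_k$ equal to the identity on $M$.
If such a diffeomorphism exists, then $f^{j-k}$ extends to a diffeomorphism of $W$.
\end{lem}
\begin{proof}
By the uniqueness of tubular neighborhoods, an equivalence gives a diffeomorphism $W_j\to W_k$ which is the identity on $S^3-\nu(J)$.
The rest of $M$ is a solid torus.
A diffeomorphism of a solid torus that fixes the boundary is isotopic to the identity rel boundary, so we can correct the map in a collar.
For the second claim, compose with $F^j$ and $F^{-k}$.
\end{proof}

\subsection{Invertible concordances and augmented links}
The following two facts are needed only for Theorem~\ref{main2}.

\begin{facts}[{\cite[Section 2]{AR}}]\label{KT}
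The knot $P=11n42$ is hyperbolic.
There are concordances $C$ from the unknot to $P$, and $C'$ from $P$ to the unknot, whose composite is the trivial concordance.
They can be chosen so that $\pi_1(S^3\times I-C)\cong\Z$.
\end{facts}

\begin{facts}[{\cite[Sections 2 and 3]{FP}}]\label{augmented}
Let $K$ be a knot with a prime, twist-reduced diagram having $n\ge2$ twist regions.
Let $L$ be the unlink formed by one crossing circle around each twist region.
Then $S^3-(K\cup L)$ is hyperbolic.
It has disjoint cusp neighborhoods in which every non-meridional slope of $K$ has length at least $2n$.
\end{facts}

\begin{lem}\label{unlink}
There is an unlink $L\subset S^3-J$ such that $M-L$ is hyperbolic.
\end{lem}
\begin{proof}
The knot $J$ has genus one, so it is prime and has a prime, twist-reduced diagram.
A prime diagram with at most three twist regions is the closure of a sum of at most three rational tangles.
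A knot of this form is not a satellite \cite{O}.
Since $J$ is a satellite, we have $n\ge4$.
By Fact~\ref{augmented}, the 0-slope of $J$ has length at least $8$.
The 6-theorem \cite{Ag,La} and geometrization show that the filling $M-L$ is hyperbolic.
\end{proof}

\section{Proofs}
\subsection{The vanishing cycles of $E(2)$}\label{cycles}
Let $a$ and $b$ be the Dehn twists about $S^1_m$ and $S^1_s$ in the fiber.
As in \cite[Section 3.1]{T}, the braid relation changes the global monodromy $(ab)^{12}$ into $(a^3b)^6$, up to a cyclic permutation.
We use one block $a^3b$.

Fix a collar $\partial E^\circ\times I$ on which the fibration is a product, with $\partial E^\circ$ at level $0$.
Choose distinct points $s_1,s_2,s_3\in S^1_s$, a point $m_4\in S^1_m$, and distinct points $\theta_1,\dots,\theta_4\in S^1_\theta$.
The block gives four disjoint thimbles $\Theta_1,\dots,\Theta_4\subset E^\circ$, which are products in the collar, with
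$$\partial\Theta_i=\{s_i\}\times S^1_m\times\{\theta_i\}\quad(i=1,2,3),\qquad
\partial\Theta_4=S^1_s\times\{m_4\}\times\{\theta_4\}.$$
The order of the $\theta_i$ is no restriction, because the first three cycles are parallel.
Each thimble has self-intersection $-1$ relative to the constant framing of its boundary in the 3-torus.

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
The disks $D_k$ have group $\Z$ and the same boundary.
By \cite[Theorem 1.2]{CP2} they are topologically isotopic rel boundary, and hence so are the disks $D_k\natural D'$.
It remains to distinguish them smoothly.
We first embed $W$ in
$$X=E(2)_{K_0}\#\CPb .$$

\smallskip
\noindent\emph{Step 1: embedding $Y$.}
With the notation of Section~\ref{twistknots}, put
$$N=S^1_s\times\Sigma\subset S^1_s\times(S^3-\nu(K_0))\subset E(2)_{K_0}.$$
For $i=1,2$, the annulus $A_i=d_i-\nu(K_0)$ joins $a_i$ to a meridian of $K_0$.
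Let $\theta_i$ be the position of this meridian along $K_0$.
Then
$$B_i=(\{s_i\}\times A_i)\cup\Theta_i\qquad(i=1,2)$$
are disjoint embedded disks, and $B_i$ meets $N$ only in $\partial B_i=\{s_i\}\times a_i$.

The vector field $\partial/\partial s$ is normal to $\{s_i\}\times A_i$.
At one end it gives the constant framing of $\partial\Theta_i$.
At the other it gives the framing of $\partial B_i$ in $N$ defined by the surface $\{s_i\}\times\Sigma$.
So $B_i$ has self-intersection $-1$ relative to the latter framing.

Surger $N$ ambiently along $B_1$ and $B_2$.
That is, replace the solid torus $\partial B_i\times D^2\subset N$ by $B_i\times\partial D^2$.
Since $d_1\subset V_1$ and $d_2\subset V_2$, the two disks leave $N$ on opposite sides.
The two faces of $N\times I$ have opposite boundary orientations.
Hence one of the surgeries has coefficient $-1$ in $N$, and the other has coefficient $+1$.

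The result is the mapping torus of $t_{a_1}^{\pm1}t_{a_2}^{\mp1}$ on $\Sigma$.
This is the figure-eight exterior $Y$, with longitude $\gamma$ and meridian $S^1_s$.
We have thus embedded $Y$ in $E(2)_{K_0}$ as a two-sided hypersurface.
It agrees with $N$ outside small neighborhoods of $B_1$ and $B_2$, and $\partial Y=S^1_s\times\gamma$.

\smallskip
\noindent\emph{Step 2: embedding $H$.}
Choose a point $p\in\Sigma$ close to $\gamma$, and take $\mu=S^1_s\times\{p\}$.
Its 0-framing is given by the parallel circles $S^1_s\times\{p'\}$.
Join $p$ to $\partial\nu(K_0)$ by an arc $\alpha\subset V_1-d_1$ whose interior misses $\Sigma$ and $\nu(K_0)$.
Let $(m_4,\theta_4)$ be the endpoint of $\alpha$, and put
$$B_4=(S^1_s\times\alpha)\cup\Theta_4 .$$
This disk misses $B_1$ and $B_2$, and meets $Y$ only in $\partial B_4=\mu$.
A normal vector field along $\alpha$ frames $S^1_s\times\alpha$.
It shows that $B_4$ has self-intersection $-1$ relative to the 0-framing of $\mu$.

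The attachment of $H$ needs framing $0$, so we must raise this number.
Consider the rim torus
$$R=\{s_3\}\times S^1_m\times S^1_\theta\times\{\tfrac12\}$$
in the collar of $\partial E^\circ$.
It has self-intersection $0$.
It misses $B_1$ and $B_2$, because $s_3\ne s_1,s_2$, and so it misses $Y$.
It meets $B_4$ transversely in the single point $(s_3,m_4,\theta_4,\frac12)$.

Orient $R$ so that this point is positive, and resolve it.
We get an embedded punctured torus with boundary $\mu$ and relative self-intersection
$$-1+2+0=1.$$
Blow up a point of this surface away from $\Theta_3$.
The proper transform $G\subset X$ has relative self-intersection $0$.
So $\nu(G)$ is a copy of $G\times D^2$ attached to $\nu(Y)=Y\times I$ along $\mu\times\{1\}$ with the 0-framing.

Now we use the third parallel cycle.
Let $B_3$ be the part of $\Theta_3$ lying beyond level $\frac12$ of the collar.
Its boundary
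$$c=\{s_3\}\times S^1_m\times\{\theta_3\}\times\{\tfrac12\}$$
is a non-separating curve in $G$, and its interior misses $G\cup Y$.
Along $c$, the vector field $\partial/\partial\theta$ is tangent to $G$ and gives the constant framing.
So $B_3$ has self-intersection $-1$ relative to $G$.

The trivialization of $\nu(G)$ can be changed by any element of $H^1(G,\partial G;\Z)$ without changing it on $\partial G$.
As $c$ is non-separating, we can choose it so that $B_3$ leaves $G\times D^2$ along $c\times\{x\}$.
Then $\nu(G)\cup\nu(B_3)$ is the manifold $H$ of Section~\ref{double}.
We obtain an embedding
$$W=\nu(Y)\cup\nu(G)\cup\nu(B_3)\subset X.$$

\smallskip
\noindent\emph{Step 3: twisting $W$.}
Put
$$X_k=(X-\operatorname{int}W)\cup_{f^k}W.$$
The support of $f$ is $S^1_s\times(\gamma\times I)$, where $\gamma\times I\subset S^3-\nu(K_0)$ is an annulus transverse to $\Sigma$.
On this set, $f$ is the product of the identity of $S^1_s$ and a Dehn twist of the annulus.

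Cutting a 3-manifold along an annulus and regluing by $k$ Dehn twists is $\pm1/k$-surgery on its core, with respect to the annulus framing.
Here this framing is the Seifert framing of $\gamma$.
The blow-up took place away from $S^1_s\times\gamma$.
By Section~\ref{twistknots},
$$X_k\cong E(2)_{K_{\pm k}}\#\CPb$$
with a fixed sign.
Fact~\ref{SW} and (\ref{alex}) now give
\begin{equation}\label{growth}
\|X_k\#\Sigma^4\|=\|X_k\|\longrightarrow\infty\qquad(|k|\to\infty)
\end{equation}
for every homotopy 4-sphere $\Sigma^4$.

\smallskip
\noindent\emph{Step 4: the disks $D_k$.}
Suppose that $f^d$ extends over $W$ for some $d\ne0$.
Then so does $f^{nd}$ for every $n$, and $X_{nd}\cong X_0$.
This contradicts (\ref{growth}).
Hence
\begin{equation}\label{noext}
f^d\text{ extends to a diffeomorphism of }W\text{ only if }d=0.
\end{equation}
By Lemma~\ref{extend}, the disks $D_k$ are pairwise inequivalent rel boundary.

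\smallskip
\noindent\emph{Step 5: the disks $D_k\natural D'$.}
Suppose that $D_j\natural D'$ and $D_k\natural D'$ are equivalent rel boundary, with $d=j-k\ne0$.
The product $J\times I$ and a reversed copy of $D'$ form a concordance from $J\#\partial D'$ to $J$.
Attach this concordance to both disks.
We find that $D_j\#S$ and $D_k\#S$ are equivalent rel boundary, where the 2-knot $S$ is the double of $D'$.

Let $W(S)$ be the exterior of $D\#S$.
It is obtained from $W$ by replacing a neighborhood $S^1\times B^3$ of an interior meridian of $D$ by the exterior of $S$.
The proof of Lemma~\ref{extend} shows that $f^d$ extends over $W(S)$.
So the manifolds
$$X_k(S)=(X-\operatorname{int}W)\cup_{f^k}W(S)$$
satisfy $X_{nd}(S)\cong X_0(S)$ for all $n$.

On the other hand, $X_k$ is simply connected, so the replaced circle lies in a ball in $X_k$.
Therefore $X_k(S)\cong X_k\#\Sigma^4$, where $\Sigma^4$ is either $S^4$ or the Gluck twist of $S$.
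This again contradicts (\ref{growth}).
\hfill$\Box$

\subsection{Proof of Theorem~\ref{main2}}\label{proofmain2}
Let $L=L_1\cup\dots\cup L_r$ be the unlink of Lemma~\ref{unlink}.
Let $Z$ and $Z'$ be the exteriors of the concordances $C$ and $C'$ of Fact~\ref{KT}.
Identify each $\nu(L_i)$ with the exterior of the unknot, so that meridians and longitudes are exchanged.
In $S^3\times I$, replace each $\nu(L_i)\times I$ by a copy of $Z$.
Call the resulting cobordism $Q$.
It contains the annulus $J\times I$.

\smallskip
\noindent\emph{The disks.}
We have $Q\cong S^3\times I$.
Indeed, if $r=1$, then $(S^3-\nu(L_1))\times I$ simply fills in the neighborhood of $C$.
In general, the components of $L$ bound disjoint disks.
After one replacement the remaining components still form an unlink, and we use induction.

Hence
$$\widehat D_k=D_k\cup(J\times I)\subset B^4\cup Q\cong B^4$$
are disks with a common boundary.
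They are topologically isotopic rel boundary, because the $D_k$ are.

The exterior of $\widehat D_k$ is $\widehat W_k=W_k\cup Q_M$, where $Q_M$ is obtained from $M\times I$ by the same replacements.
The inclusion $\nu(L_i)\to Z$ induces an isomorphism on fundamental groups.
By van Kampen's theorem, $\pi_1(\widehat W_k)=\pi_1(W_k)=\Z$.

\smallskip
\noindent\emph{Symmetries of the boundary.}
The common boundary $\widehat M$ of the $\widehat W_k$ is the union of $M-\nu(L)$ and $r$ copies of $S^3-\nu(P)$.
All these pieces are hyperbolic, so the tori $T_i=\partial\nu(L_i)$ form the JSJ decomposition of $\widehat M$.
Let $\Gamma$ be the mapping class group of $\widehat M$, and let $\Gamma_0$ be the subgroup generated by torus twists along the $T_i$.
The JSJ decomposition is unique up to isotopy, and each piece has a finite mapping class group.
Hence $\Gamma_0$ has finite index in $\Gamma$; see \cite{Jo}.

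Every element of $\Gamma_0$ extends over every $\widehat W_k$.
To see this, represent it by a map $g$ supported in collars of the $T_i$ inside $M-\nu(L)$.
Extend $g$ over $Q_M$ by $g\times\mathrm{id}$ on $(M-\nu(L))\times I$, and by the identity on the copies of $Z$.
On the inner boundary $M$, this map is a product of twists along the boundaries of the solid tori $\nu(L_i)$.
Rotating these solid tori gives an isotopy from it to the identity.
So it extends over $W_k$ using a collar.

\smallskip
\noindent\emph{Distinguishing the exteriors.}
Suppose that a diffeomorphism $\widehat W_j\to\widehat W_k$ restricts to an element of $\Gamma_0$.
By the previous paragraph, we may assume that it is the identity on $\widehat M$.

Build a cobordism $Q'_M$ starting at $\widehat M$ in the same way as $Q_M$, using $Z'$ in place of $Z$.
By Fact~\ref{KT}, $Q_M\cup Q'_M$ is a product cobordism on $M$.
Extend our diffeomorphism by the identity over $Q'_M$.
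The product structure is the same for $j$ and $k$, so we obtain a diffeomorphism $W_j\to W_k$ equal to the identity on $M$.
By Lemma~\ref{extend} and (\ref{noext}), $j=k$.

Finally, fix $k_0$.
For each $k$ with $\widehat W_k\cong\widehat W_{k_0}$, choose a diffeomorphism $\Phi_k\colon\widehat W_{k_0}\to\widehat W_k$.
If $j\ne k$, then $\Phi_k\Phi_j^{-1}$ does not restrict to an element of $\Gamma_0$.
So the restrictions of the $\Phi_k$ lie in distinct right cosets of $\Gamma_0$.
Thus each diffeomorphism type occurs at most $[\Gamma:\Gamma_0]$ times among the $\widehat W_k$, and infinitely many types occur.
\hfill$\Box$

\end{document}
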